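\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\G}{\varGamma}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\bs}{\backslash}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[A holomorphic surjection between ball quotients]
{A holomorphic surjection between compact ball quotients
of dimensions $3$ and $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

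\begin{document}

\begin{abstract}
We construct a surjective holomorphic map from a compact ball quotient of
dimension $3$ onto a compact ball quotient of dimension $2$. This answers a
question of Siu. The map comes from a comparison of the monodromy of two
hypergeometric integrals, and it is a retraction onto a totally geodesic
surface. We also show that, up to finite coverings, every compact totally
geodesic complex surface in this threefold is a holomorphic retract.
\end{abstract}

\maketitle

\section{Introduction}
Few kinds of holomorphic surjections between compact quotients of complex
balls are known. Apart from unramified coverings and maps between curves, the
classical ones are Livn\'e's fibrations of surfaces over curves \cite{Li} and
the ramified maps between surfaces of Mostow \cite{M1} and Toledo \cite{To}.
Siu asks in \cite{S} whether there is a surjective holomorphic map
$X^m\to Y^n$ between compact ball quotients of dimensions $m>n\ge2$.

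In this paper we construct such a map for $(m,n)=(3,2)$. Here a compact ball
quotient is the quotient of the ball $\B^n$ by a torsion-free cocompact
lattice in $\PU(n,1)$, and all dimensions are complex.

Koziarz and Mok prove in \cite{KM} that such a map cannot be a submersion.
For further restrictions and later discussions of the problem, see
\cite[Theorem 1.7]{BFMS} and \cite[\S1]{BMSU}. The work closest to ours is
that of Deraux \cite{D}. He studies the maps between Deligne--Mostow quotients
given by forgetting marked points, tests them by divisibility of ramification
orders, and obtains a retraction of a threefold onto a totally geodesic
submanifold. For compact quotients with $m>n\ge2$, however, he presents his
classification as possible evidence that no surjection exists; see the
introduction of the arXiv version of \cite{D}.

We apply the method of forgetful maps to the weights
$$
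\mu=\frac1{10}(2,3,3,3,3,6),\qquad \nu=\frac1{10}(3,3,3,3,8).
$$
They satisfy Mostow's half-integrality condition, but not Picard's integrality
condition. We recall the corresponding lattices $\G_\mu\subset\PU(3,1)$ and
$\G_\nu\subset\PU(2,1)$ in \S\ref{sec:integrals}. The map forgetting the point
of weight $2/10$ contracts a boundary divisor to a point. The local exponents
of the two integrals along this divisor are $-1/10$ and $1/10$, so that the two
circuit transformations have the same order. From this fact we obtain in
Theorem \ref{th:equivariant} a surjective homomorphism $\G_\mu\to\G_\nu$ and an
equivariant holomorphic map $\B^3\to\B^2$.

We pass to manifolds in \S\ref{sec:retraction}. Theorem \ref{th:main} gives a
holomorphic retraction of a compact ball quotient $X$ of dimension $3$ onto an
embedded totally geodesic surface $Y$, which settles Siu's question.
Consequently $\pi_1(X)$ is a semidirect product of a finitely generated normal
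subgroup and $\pi_1(Y)$.

Finally, we use the arithmeticity of $\G_\mu$. We show in Theorem
\ref{th:all} that every compact totally geodesic complex surface in $X$ becomes
a holomorphic retract after finite coverings. This is a holomorphic analogue,
for one commensurability class, of the virtual retractions of real hyperbolic
manifolds in \cite{BHW}. We also see that the target of a surjection can be
taken to be Hirzebruch's surface associated with the complete quadrilateral.
We do not treat other pairs $(m,n)$, or Siu's companion question on
holomorphic embeddings.

\section{Hypergeometric integrals and ball quotients}
\label{sec:integrals}
Let $N$ be a set of $n+3$ indices, one of which is denoted by $\infty$. Let
$\kappa=(\kappa_i)_{i\in N}$ be rational numbers, and put
$\kappa_I=\sum_{i\in I}\kappa_i$ for $I\subset N$. We assume that
\begin{equation}
\label{eq:weights}
0<\kappa_i<1,\qquad \kappa_N=2,\qquad \kappa_I\ne1\quad(I\subset N).
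\end{equation}
We fix a subset $N_1\subset N-\{\infty\}$ on which $\kappa$ is constant, and
denote its symmetric group by $\Sigma$.

Let $Q_\kappa$ be the space of tuples $z=(z_i)_{i\in N}$ of distinct points of
$\P^1$ modulo $\mathrm{PGL}_2(\C)$. By allowing the points indexed by $I$ to
coincide when $\kappa_I<1$, we obtain a compact complex manifold
$\ol Q_\kappa$ of dimension $n$. Local coordinates on it are given by fixing
three distinct points of the tuple and moving the others. Let $\wt Q_\kappa$ be
the universal covering of $Q_\kappa$, and let $G_\kappa$ be the group of lifts
to $\wt Q_\kappa$ of the elements of $\Sigma$. For $n\ge2$, which we assume,
$\Sigma$ acts faithfully on $Q_\kappa$, and $G_\kappa$ is an extension of
$\Sigma$ by $\pi_1(Q_\kappa)$.

We normalize $z_\infty=\infty$ and consider the integrals
\begin{equation}
\label{eq:integral}
\int_\delta\ \prod_{i\ne\infty}(x-z_i)^{-\kappa_i}\,dx,\qquad
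\delta\in H_1^{lf}(\P^1-\{z_i\}_{i\in N},\cL),
\end{equation}
where $\cL$ is the local system spanned by the branches of the integrand. This
locally finite twisted homology group has dimension $n+1$. The integrals over a
basis, continued along with $z$, define the period map
$w_\kappa:\wt Q_\kappa\to\P^n$. By \cite[\S\S2--3]{DM}, it is locally
biholomorphic and takes its values in a ball $\B^n\subset\P^n$. It is
equivariant with respect to the monodromy representation
$$
\theta_\kappa:G_\kappa\to \mathrm{Aut}(\B^n)=\PU(n,1).
$$
We set $\G_\kappa=\theta_\kappa(G_\kappa)$. We use the following theorem of
Deligne and Mostow \cite{DM} and Mostow \cite{M2}; see also \cite{Th}.

\begin{theorem}
\label{th:DM}
In addition to (\ref{eq:weights}), suppose that
$$
(1-\kappa_i-\kappa_j)^{-1}\in
\begin{cases}
\frac12\Z& \text{if } i,j\in N_1,\\
\Z& \text{otherwise},
\end{cases}
$$
for all $i\ne j$ with $\kappa_i+\kappa_j<1$. Then $\G_\kappa$ is a cocompact
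lattice in $\PU(n,1)$, and the map induced by $w_\kappa$ extends to an
isomorphism of complex spaces
$\ol Q_\kappa/\Sigma\simeq\G_\kappa\bs\B^n$.
\end{theorem}

The next two lemmas are standard; compare \cite[\S2, \S9]{DM}. We include
their proofs, since our construction depends on the exact exponents.

\begin{lemma}
\label{lem:basis}
Let $I$ be a non-empty proper subset of $N$. Let $T$ and $T'$ be disjoint
trees in $\P^1$ with vertex sets $\{z_i\}_{i\in I}$ and $\{z_i\}_{i\notin I}$.
Then their $n+1$ open edges, each loaded with a branch of the integrand, form a
basis of the twisted homology group in (\ref{eq:integral}).
\end{lemma}
\begin{proof}
The complement of $T\cup T'$ in $\P^1$ is homeomorphic to an annulus. Since
$\kappa_I\notin\Z$, the monodromy of $\cL$ on it is non-trivial, and all of its
locally finite twisted homology groups vanish. The long exact sequence for the
closed subset of $\P^1-\{z_i\}_{i\in N}$ formed by the open edges gives the
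assertion.
\end{proof}

\begin{lemma}
\label{lem:local}
Let $I\subset N-\{\infty\}$ have $r+1$ elements, where $1\le r\le n$. Put
$z_i=c+ty_i$ for $i\in I$, where the $y_i$ are distinct and $c$ differs from
all $z_j$ with $j\notin I$. For small $t\ne0$, each branch of $w_\kappa$ is
expressed in suitable homogeneous coordinates as
$$
[\,t^{1-\kappa_I}J_1:\dots:t^{1-\kappa_I}J_r:J_{r+1}:\dots:J_{n+1}\,],
$$
where the $J_k$ are holomorphic at $t=0$. If $I=\{1,2\}$,
$\kappa_1=\kappa_2$ and $(y_1,y_2)=(1,-1)$, then the $J_k$ can be taken to be
even in $t$.
\end{lemma}
\begin{proof}
Choose a tree $T\subset\C$ with vertices $y_i$ $(i\in I)$ and edges
$\delta_1,\dots,\delta_r$, and a tree $T'\subset\P^1-\{c\}$ with vertices $z_j$
$(j\notin I)$. For small $t$, we can apply Lemma \ref{lem:basis} to $c+tT$ and
$T'$. By the substitution $x=c+ts$, the integral over $c+t\delta_k$ is
$t^{1-\kappa_I}J_k$ with
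\begin{equation}
\label{eq:inner}
J_k=\int_{\delta_k}\prod_{i\in I}(s-y_i)^{-\kappa_i}
\prod_{j\notin I\cup\{\infty\}}(c+ts-z_j)^{-\kappa_j}\,ds.
\end{equation}
On the edges of $T'$, the integrand is
$$
(x-c)^{-\kappa_I}\prod_{i\in I}\Big(1-\frac{ty_i}{x-c}\Big)^{-\kappa_i}
\prod_{j\notin I\cup\{\infty\}}(x-z_j)^{-\kappa_j}.
$$
In both cases, the factors containing $t$ are holomorphic and uniformly
bounded near $t=0$. The other factors are integrable, since all weights are
less than $1$. Hence the $J_k$ are holomorphic at $t=0$.

In the last case, take $T=[-1,1]$. The change $s\mapsto-s$ shows that $J_1$ is
even in $t$, and the integrand on $T'$ is itself even in $t$.
\end{proof}

\section{Comparison of the monodromy representations}
\label{sec:monodromy}
From now on $N_1=\{1,2,3,4\}$ and $\Sigma=S_4$. We take
\begin{align*}
\mu&=(\mu_0,\mu_1,\mu_2,\mu_3,\mu_4,\mu_\infty)=\tfrac1{10}(2,3,3,3,3,6),\\
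\nu&=(\nu_1,\nu_2,\nu_3,\nu_4,\nu_\infty)=\tfrac1{10}(3,3,3,3,8).
\end{align*}
Both satisfy (\ref{eq:weights}). For distinct $i,j\in N_1$, we have
\begin{align*}
(1-\mu_i-\mu_j)^{-1}&=\tfrac52,& (1-\mu_0-\mu_i)^{-1}&=2,\\
(1-\mu_0-\mu_\infty)^{-1}&=5,& (1-\mu_i-\mu_\infty)^{-1}&=10,
\end{align*}
together with $(1-\nu_i-\nu_j)^{-1}=\frac52$ and $\nu_i+\nu_\infty>1$. Thus
Theorem \ref{th:DM} gives cocompact lattices $\G_\mu\subset\PU(3,1)$ and
$\G_\nu\subset\PU(2,1)$, and a quotient map
$$
p:\B^3\to\G_\mu\bs\B^3=\ol Q_\mu/\Sigma.
$$

Let $\varphi:Q_\mu\to Q_\nu$ be the map forgetting $z_0$. Under the
normalization $(z_0,z_\infty)=(0,\infty)$, we have
$$
Q_\mu=\{[z_1:z_2:z_3:z_4]\in\P^3\mid z_i\ne0,\ z_i\ne z_j\ (i\ne j)\},
$$
and $\varphi$ is the linear projection from $[1:1:1:1]$. It is a
$\Sigma$-equivariant fiber bundle with connected fibers. We fix a lift
$\wt\varphi:\wt Q_\mu\to\wt Q_\nu$. It is equivariant with respect to a
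surjective homomorphism $\varphi_*:G_\mu\to G_\nu$, and we set
$$
\theta'=\theta_\nu\circ\varphi_*:G_\mu\to\G_\nu.
$$

Let $Q'_\mu$ be the open subset of $Q_\mu$ on which $\Sigma$ acts freely. We
put $U=Q'_\mu/\Sigma$ and $\B^\circ=p^{-1}(U)$, and denote by $\wt U$ the
preimage of $Q'_\mu$ in $\wt Q_\mu$.

\begin{lemma}
\label{lem:covering}
The set $Q_\mu-Q'_\mu$ has dimension at most $1$, and $\pi_1(U)=G_\mu$. The map
$p:\B^\circ\to U$ is an unramified covering, and $w_\mu$ induces an isomorphism
$(\ker\theta_\mu)\bs\wt U\simeq\B^\circ$. In particular,
$\pi_1(\B^\circ)=\ker\theta_\mu$.
\end{lemma}
\begin{proof}
A point of $Q_\mu$ fixed by $\sigma\ne1$ is given by an eigenvector of the
permutation matrix of $\sigma$. Its eigenvalue is not $1$, since the $z_i$ are
distinct. Such an eigenspace has dimension at most $2$, which gives the first
assertion. Hence $\wt U$ is simply connected. Since $G_\mu$ acts freely on it
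with quotient $U$, we have $\pi_1(U)=G_\mu$.

The composite $p\circ w_\mu:\wt U\to U$ is the universal covering. By the
equivariance of $w_\mu$, we have $w_\mu(\wt U)=\B^\circ$. As $w_\mu$ is locally
biholomorphic, so is $p$ on $\B^\circ$. Thus $\G_\mu$ acts freely on
$\B^\circ$, and $\B^\circ\to U$ is the Galois covering associated with
$\theta_\mu$.
\end{proof}

Let $D_{ij}$ be the image in $\ol Q_\mu/\Sigma$ of the divisor $z_i=z_j$. The
complement of $U$ has four irreducible components of dimension $2$, namely
$D_{12}$, $D_{01}$, $D_{0\infty}$ and $D_{4\infty}$. The second column of
Table \ref{tab:orders} gives discs in $\ol Q_\mu$ with coordinate $t$, the other
parameters being general constants. They meet the corresponding divisors
transversally at $t=0$. For the last two, this is seen in the coordinates
$(x-1)/t$ and $x/t$ of $\P^1$, in which the point approaching $\infty$ is
$-1/t$ and $1/t$, respectively, and all other points are constant.

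\begin{table}[hbt]
$$
\begin{array}{|c|c|c|c|c|}
\hline
\text{divisor}&(z_1,z_2,z_3,z_4)&\text{loop}&
\text{order under }\theta_\mu&\text{order under }\theta'\\
\hline
D_{12}&(c+t,\ c-t,\ z_3,\ 1)&\gamma_1&5&5\\
D_{01}&(t,\ z_2,\ z_3,\ 1)&\gamma_2&2&1\\
D_{0\infty}&(1+ty_1,\dots,1+ty_4)&\gamma_3&5&1\\
D_{4\infty}&(ty_1,\ ty_2,\ ty_3,\ 1)&\gamma_4&10&10\\
\hline
\end{array}
$$
\caption{Loops around the boundary divisors}
\label{tab:orders}
\end{table}

Five general points of $\P^1$ have no non-trivial projective symmetry. Hence
the stabilizer in $\Sigma$ of the center of the disc is trivial in the last
three cases. In the first case it is generated by the transposition $(12)$,
which acts as $t\mapsto-t$. Thus a small loop $\gamma_1$ in $U$ around
$D_{12}$ is given by a half turn of $t$, and small loops
$\gamma_2,\gamma_3,\gamma_4$ around the other divisors are given by a full
turn of $t$. We regard them as elements of $G_\mu$, defined up to conjugation.

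\begin{proposition}
\label{prop:orders}
The orders of $\theta_\mu(\gamma_k)$ and $\theta'(\gamma_k)$ are as in Table
\ref{tab:orders}. In particular, the latter divides the former for every $k$.
\end{proposition}
\begin{proof}
We write $e(a)=\exp(2\pi\sqrt{-1}a)$, and apply Lemma \ref{lem:local}.

For $\gamma_1$, take $I=\{1,2\}$. Then $1-\mu_I=1-\nu_I=2/5$, and the $J_k$
are even. A half turn of $t$ gives the circuit matrices
$$
\diag(e(\tfrac15),1,1,1),\qquad \diag(e(\tfrac15),1,1)
$$
for $\mu$ and $\nu$. Both have projective order $5$.

For $\gamma_2$ and $\gamma_3$, take $I=\{0,1\}$ and $I=\{1,2,3,4\}$. Then
$1-\mu_I$ is $1/2$ and $-1/5$, so the orders under $\theta_\mu$ are $2$ and
$5$. In these cases the five points other than $z_0$ remain distinct at the
center of the disc in $\ol Q_\mu$. Hence $\varphi$ extends to a map from the
whole disc to $Q_\nu$, and $\varphi_*(\gamma_2)=\varphi_*(\gamma_3)=1$.

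For $\gamma_4$, take $I=\{0,1,2,3\}$ with $c=y_0=0$ for $\mu$, and
$I=\{1,2,3\}$ for $\nu$. The exponents are
$$
1-\frac{2+3+3+3}{10}=-\frac1{10},\qquad 1-\frac{3+3+3}{10}=\frac1{10}.
$$
The circuit matrices are
$$
\diag\big(e(-\tfrac1{10}),e(-\tfrac1{10}),e(-\tfrac1{10}),1\big),\qquad
\diag\big(e(\tfrac1{10}),e(\tfrac1{10}),1\big),
$$
and both have projective order $10$.
\end{proof}

\begin{proposition}
\label{prop:kernel}
We have $\ker\theta_\mu\subset\ker\theta'$.
\end{proposition}
\begin{proof}
The ball is simply connected, and $\B^3-\B^\circ$ is a proper closed analytic
subset of it. Hence $\ker\theta_\mu=\pi_1(\B^\circ)$ is normally generated by
small loops around the two-dimensional irreducible components of this subset.

Let $A$ be such a component. Since $p$ has discrete fibers, it maps a general
point of $A$ to a general point of one of the four divisors in Table
\ref{tab:orders}. There it takes the form
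$(v_1,v_2,v_3)\mapsto(v_1^d,v_2,v_3)$ for some $d\ge1$, where $A=\{v_1=0\}$.
Thus a small loop around $A$ is conjugate in $G_\mu$ to $\gamma_k^d$ for some
$k$. As this loop belongs to $\ker\theta_\mu$, the order of
$\theta_\mu(\gamma_k)$ divides $d$. By Proposition \ref{prop:orders}, we have
$\theta'(\gamma_k^d)=1$.
\end{proof}

These results give the following theorem.

\begin{theorem}
\label{th:equivariant}
There are a surjective homomorphism $\rho:\G_\mu\to\G_\nu$ and a holomorphic
map $F:\B^3\to\B^2$ such that
\begin{equation}
\label{eq:F}
F\circ w_\mu=w_\nu\circ\wt\varphi,\qquad
F\circ g=\rho(g)\circ F\quad(g\in\G_\mu).
\end{equation}
\end{theorem}
\begin{proof}
By Proposition \ref{prop:kernel}, the surjection $\theta'$ factors as
$\rho\circ\theta_\mu$, and $w_\nu\circ\wt\varphi$ is invariant under
$\ker\theta_\mu$. By Lemma \ref{lem:covering}, this map descends to a
$\rho$-equivariant holomorphic map $F:\B^\circ\to\B^2$. It has rank $2$, since
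$\varphi$ is a submersion and $w_\nu$ is locally biholomorphic.

Regard $\B^2$ as the unit ball in $\C^2$. By Riemann's extension theorem, $F$
extends to a holomorphic map from $\B^3$ to the closed unit ball. Since it is
not constant, the maximum principle shows that its image lies in $\B^2$. The
identities (\ref{eq:F}) hold everywhere by continuity.
\end{proof}

\section{A holomorphic retraction}
\label{sec:retraction}
We study $F$ over the divisor $D_{0\infty}$. Note that
$\mu_0+\mu_\infty=\nu_\infty$. By a subball we mean a non-empty intersection
of $\B^3$ and a plane in $\P^3$. The subballs are the complete totally geodesic
complex surfaces in $\B^3$.

\begin{proposition}
\label{prop:subball}
There is a subball $\B'$ such that its stabilizer $\G'$ in $\G_\mu$ acts
cocompactly on it, and $F|_{\B'}:\B'\to\B^2$ is biholomorphic.
\end{proposition}
\begin{proof}
Put $z_0=0$ and $z_i=1+ty_i$ $(1\le i\le4)$. Here $t>0$ is small,
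$(y_1,y_2)=(0,1)$, and $y=(y_1,\dots,y_4,\infty)$ runs over a small ball in
$Q_\nu$. By Lemma \ref{lem:local}, a branch of $w_\mu$ is
$$
w_\mu(t,y)=[J_1:J_2:J_3:t^{1/5}J_4]
$$
in suitable coordinates $[u_1:u_2:u_3:u_4]$. By (\ref{eq:inner}), we have
$$
J_k(0,y)=\int_{\delta_k}\prod_{i=1}^4(s-y_i)^{-3/10}\,ds\qquad(k=1,2,3).
$$
Lemma \ref{lem:basis} with $T'=\{\infty\}$ shows that these are the integrals
for $\nu$ over a basis. Since $\varphi(z)=y$, it follows from (\ref{eq:F}) that
\begin{equation}
\label{eq:linear}
F(w_\mu(t,y))=[J_1(0,y):J_2(0,y):J_3(0,y)]
\end{equation}
in suitable coordinates of $\P^2$, independent of $t$ and $y$.

As $t\to0$, the point $w_\mu(t,y)$ tends to
$$
a(y)=[J_1(0,y):J_2(0,y):J_3(0,y):0].
$$
We claim that $a(y)\in\B^3$. Indeed, $p(w_\mu(t,y))$ converges to a point of
$D_{0\infty}$. The preimage of a small neighborhood of this point is a disjoint
union of relatively compact open subsets of $\B^3$, and the path $w_\mu(t,y)$
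eventually stays in one of them.

Thus $\B'=\B^3\cap\{u_4=0\}$ is a subball. The points $a(y)$ fill an open
subset of it, since $w_\nu$ is locally biholomorphic. By (\ref{eq:linear}) and
the identity theorem, we have
$$
F([u_1:u_2:u_3:0])=[u_1:u_2:u_3]
$$
on $\B'$. Hence $F|_{\B'}$ is biholomorphic onto an open subset of $\B^2$.

The circuit transformation for a full turn of $t$ is an element of $\G_\mu$
whose fixed set in $\B^3$ is $\B'$. So each translate of $\B'$ is the fixed set
of an element of $\G_\mu$, and only finitely many translates meet a given
compact set. Take a compact set $C$ with $\G_\mu C=\B^3$, and let
$g_1\B',\dots,g_l\B'$ be the translates meeting $C$. Then
$C'=\B'\cap\bigcup_j g_j^{-1}C$ is compact and $\B'=\G'C'$.

It follows that $F(\B')=\rho(\G')F(C')$. This set is closed in $\B^2$, since
$\G_\nu$ acts properly discontinuously. As it is also open, it is equal to
$\B^2$.
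\end{proof}

By Selberg's lemma, $\G_\mu$ has torsion-free subgroups of finite index.

\begin{theorem}
\label{th:main}
Let $\varLambda$ be a torsion-free subgroup of finite index in $\G_\mu$, and
let $S$ be a subgroup of finite index in $\varLambda\cap\G'$. Put
$$
\varPi=\varLambda\cap\rho^{-1}(\rho(S)),\qquad
X=\varPi\bs\B^3,\qquad Y=\rho(S)\bs\B^2.
$$
Then $X$ and $Y$ are compact ball quotients of dimensions $3$ and $2$, and $F$
induces a surjective holomorphic map $f:X\to Y$. Moreover, there is a totally
geodesic holomorphic embedding $j:Y\to X$ with $f\circ j=\mathrm{id}_Y$.
\end{theorem}
\begin{proof}
The group $S$ acts freely and cocompactly on $\B'$. By Proposition
\ref{prop:subball} and (\ref{eq:F}), $\rho$ is injective on $S$, the group
$\rho(S)$ acts freely and cocompactly on $\B^2$, and $F$ induces an isomorphism
$S\bs\B'\simeq Y$. In particular, $\rho(S)$ has finite index in the discrete
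group $\G_\nu$. Hence $\varPi$ has finite index in $\varLambda$, and $X$ is a
compact ball quotient.

Since $\rho(\varPi)=\rho(S)$, the map $F$ descends to $f:X\to Y$. Since
$S\subset\varPi$, the inclusion $\B'\subset\B^3$ gives a totally geodesic
holomorphic immersion $j:Y\simeq S\bs\B'\to X$. We have
$f\circ j=\mathrm{id}_Y$ by construction. Therefore $f$ is surjective and $j$
is an embedding.
\end{proof}

\begin{cor}
\label{cor:kernel}
The fibers of $f$ are connected. The kernel $K$ of
$f_*:\pi_1(X)\to\pi_1(Y)$ is the image of the fundamental group of a general
fiber. In particular, $K$ is finitely generated and
$\pi_1(X)=K\rtimes\pi_1(Y)$.
\end{cor}
\begin{proof}
Let $X\to Y'\to Y$ be the Stein factorization. The surface $Y'$ is irreducible,
and $j$ gives a section of the finite map $Y'\to Y$. Hence $Y'=Y$, and the
fibers are connected.

Let $Y^\circ$ be the Zariski open set of regular values of $f$, and put
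$X^\circ=f^{-1}(Y^\circ)$. Then $X^\circ\to Y^\circ$ is a fiber bundle with a
section, and $\pi_1(X^\circ)\to\pi_1(X)$ is surjective. Thus every element of
$\pi_1(X)$ has the form $\alpha\cdot j_*(\beta)$, where $\alpha$ comes from a
fiber and $\beta\in\pi_1(Y)$. Its image under $f_*$ is $\beta$, which proves
the assertions.
\end{proof}

\begin{remark}
The map $f$ is not a submersion, in agreement with \cite{KM}. In fact, along
the last disc of Table \ref{tab:orders} we have
$w_\nu=[t^{1/10}J_1:t^{1/10}J_2:J_3]$, with
$$
J_3|_{t=0}=\int_1^\infty x^{-9/10}(x-1)^{-3/10}\,dx\ne0.
$$
Hence $F$ contracts each irreducible component of $p^{-1}(D_{4\infty})$ to a
point.
\end{remark}

\section{Totally geodesic surfaces}
\label{sec:geodesic}
We set $E=\Q(\exp(2\pi\sqrt{-1}/5))$ and $k=\Q(\sqrt5)$, and denote by $\cO$
the ring of integers of $E$. We call a Hermitian form $h$ on $E^{n+1}$
admissible if its signature is $(n,1)$ at the given real place of $k$ and
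$(n+1,0)$ at the other. The image $\PU(h,\cO)$ of its integral unitary group
$\mathrm{U}(h,\cO)$ is a cocompact lattice acting on the ball of negative
lines.

We use two known results.
\begin{enumerate}
\item
Suppose that $\kappa$ satisfies the conditions of Theorem \ref{th:DM}, that its
least common denominator is $5$ or $10$, and that the fractional parts of the
$3\kappa_i$ have sum $1$ or $n+2$. Then, in suitable coordinates, $\G_\kappa$
is commensurable with $\PU(h,\cO)$ for an admissible form $h$; see
\cite[\S12]{DM}.
\item
Non-degenerate Hermitian forms over $E/k$ are classified by their dimension,
their determinant modulo norms from $E^\times$, and their signatures at the
real places of $k$; see \cite{La}.
\end{enumerate}
For $\mu$ and $\nu$, the sums in (1) are
$$
\frac{6+9+9+9+9+8}{10}=5,\qquad \frac{9+9+9+9+4}{10}=4.
$$
Thus (1) applies to both. We fix an admissible form $h$ on $E^4$ for
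$\G_\mu$. Every subball is of the form $\B_v=\B^3\cap\P(v^\perp)$, where
$v\in\C^4$ and $h(v,v)>0$.

\begin{lemma}
\label{lem:rational}
If the stabilizer of $\B_v$ in a lattice commensurable with $\G_\mu$ acts
cocompactly on $\B_v$, then $v$ is proportional to a vector in $E^4$.
\end{lemma}
\begin{proof}
Let $H$ be the stabilizer of $\C v$ in $\mathrm{U}(h,\cO)$. Its image in
$\mathrm{Aut}(\B_v)=\PU(2,1)$ is a cocompact lattice. By Borel's density
theorem, $H$ acts irreducibly on $v^\perp$. Hence $\C v$ is the only
$H$-invariant line in $\C^4=\C v\oplus v^\perp$. Since $H$ consists of matrices
over $E$, this line is stable under $\mathrm{Aut}(\C/E)$. Therefore it is
defined over $E$.
\end{proof}

The next lemma uses the fact that the rank of $h$ is even.

\begin{lemma}
\label{lem:transitive}
Let $v,v'\in E^4$ satisfy $h(v,v)>0$ and $h(v',v')>0$. Then there is
$g\in\PU(3,1)$ such that $g\B_{v'}=\B_v$ and $g^{-1}\G_\mu g$ is commensurable
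with $\G_\mu$.
\end{lemma}
\begin{proof}
Since $h$ is admissible, $\lambda=h(v,v)/h(v',v')\in k$ is totally positive.
Thus $\lambda h$ and $h$ have the same signatures. Their determinants differ by
$\lambda^4$, which is the norm of $\lambda^2$. By (2), there is
$g_1\in\mathrm{GL}_4(E)$ such that
$$
h(g_1x,g_1y)=\lambda h(x,y)\qquad(x,y\in E^4).
$$
The vectors $g_1v'$ and $v$ have the same non-zero norm. By Witt's theorem,
there is an isometry $g_2$ of $(E^4,h)$ with $g_2g_1v'=v$.

The similitude $g=g_2g_1$ preserves $\B^3$ and maps $\B_{v'}$ to $\B_v$. The
group $g^{-1}\mathrm{U}(h,\cO)g$ is the stabilizer of $g^{-1}\cO^4$ in the
unitary group of $(E^4,h)$. As the $\cO$-lattices $g^{-1}\cO^4$ and $\cO^4$ are
commensurable, so are their stabilizers.
\end{proof}

\begin{theorem}
\label{th:all}
Let $X_0=\G\bs\B^3$, where $\G$ is torsion-free and commensurable with
$\G_\mu$. Let $Y_0\to X_0$ be a totally geodesic holomorphic immersion of a
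compact connected complex surface. Then there are finite unramified coverings
$X\to X_0$ and $Y\to Y_0$ such that the immersion lifts to an embedding
$j:Y\to X$, and there is a holomorphic map $f:X\to Y$ with
$f\circ j=\mathrm{id}_Y$.
\end{theorem}
\begin{proof}
We can write $Y_0=S_0\bs\B''$, where $\B''$ is a subball and $S_0\subset\G$
acts cocompactly on it. By Proposition \ref{prop:subball} and Lemmas
\ref{lem:rational} and \ref{lem:transitive}, there is $g\in\PU(3,1)$ such that
$g\B'=\B''$ and $g^{-1}\G g$ is commensurable with $\G_\mu$. After conjugation
by $g$, we may assume that $\B''=\B'$.

Put $\varLambda=\G\cap\G_\mu$ and $S=S_0\cap\varLambda$. Then $S$ has finite
index in $S_0$. It therefore acts cocompactly on $\B'$, and has finite index in
$\varLambda\cap\G'$. Apply Theorem \ref{th:main} to $\varLambda$ and $S$. The
resulting manifolds $X=\varPi\bs\B^3$ and $Y\simeq S\bs\B'$ are finite
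coverings of $X_0$ and $Y_0$, and $j$ and $f$ have the required properties.
\end{proof}

We can also prescribe the target within its commensurability class.

\begin{cor}
\label{cor:target}
Let $Y_1$ be a compact ball quotient of dimension $2$ whose lattice is
commensurable with $\PU(h_1,\cO)$ for an admissible form $h_1$ on $E^3$. Then
there is a surjective holomorphic map from a compact ball quotient of
dimension $3$ onto $Y_1$.
\end{cor}
\begin{proof}
Let $h_2$ be an admissible form for $\G_\nu$. The number
$\lambda=\det h_1/\det h_2$ is totally positive, and
$\det(\lambda h_2)=\lambda^2\det h_1$. By (2), the forms $\lambda h_2$ and
$h_1$ are isometric. Hence we can write $Y_1=\G_1\bs\B^2$ with $\G_1$
commensurable with $\G_\nu$. In Theorem \ref{th:main}, take
$S=\varLambda\cap\G'\cap\rho^{-1}(\G_1\cap\G_\nu)$. Then $Y$ covers $Y_1$, and
the composite $X\to Y\to Y_1$ is surjective.
\end{proof}

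\begin{remark}
Hirzebruch's ball quotient in \cite{H}, obtained from the Kummer covering of
exponent $5$ along the complete quadrilateral, has a lattice of finite index in
the monodromy group for the weights $\frac15(2,2,2,2,2)$; see \cite{YY}. For
these weights the sum in (1) is equal to $1$. Thus Corollary \ref{cor:target}
applies to this surface.
\end{remark}

\begin{thebibliography}{BMSU}

\bibitem[BFMS]{BFMS}
U. Bader, D. Fisher, N. Miller and M. Stover,
Arithmeticity, superrigidity and totally geodesic submanifolds of complex
hyperbolic manifolds, \emph{Invent. Math.} \textbf{233} (2023), 169--222.

\bibitem[BMSU]{BMSU}
G. Baldi, N. Miller, M. Stover and E. Ullmo,
Rich representations and superrigidity, arXiv:2402.03601.

\bibitem[BHW]{BHW}
N. Bergeron, F. Haglund and D. T. Wise,
Hyperplane sections in arithmetic hyperbolic manifolds,
\emph{J. London Math. Soc.} (2) \textbf{83} (2011), 431--448.

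\bibitem[DM]{DM}
P. Deligne and G. D. Mostow,
Monodromy of hypergeometric functions and non-lattice integral monodromy,
\emph{Publ. Math. IH\'ES} \textbf{63} (1986), 5--89.

\bibitem[D]{D}
M. Deraux,
Forgetful maps between Deligne--Mostow ball quotients,
\emph{Geom. Dedicata} \textbf{150} (2011), 377--389; arXiv:0811.4286.

\bibitem[H]{H}
F. Hirzebruch,
Arrangements of lines and algebraic surfaces, in
\emph{Arithmetic and Geometry II}, Progr. Math. \textbf{36},
Birkh\"auser, 1983, 113--140.

\bibitem[KM]{KM}
V. Koziarz and N. Mok,
Nonexistence of holomorphic submersions between complex unit balls equivariant
with respect to a lattice and generalizations,
\emph{Amer. J. Math.} \textbf{132} (2010), 1347--1363.

\bibitem[La]{La}
W. Landherr,
\"Aquivalenz Hermitescher Formen \"uber einem beliebigen algebraischen
Zahlk\"orper, \emph{Abh. Math. Sem. Univ. Hamburg} \textbf{11} (1936),
245--248.

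\bibitem[Li]{Li}
R. Livn\'e,
\emph{On certain covers of the universal elliptic curve},
Ph.D. thesis, Harvard University, 1981.

\bibitem[M1]{M1}
G. D. Mostow,
On a remarkable class of polyhedra in complex hyperbolic space,
\emph{Pacific J. Math.} \textbf{86} (1980), 171--276.

\bibitem[M2]{M2}
G. D. Mostow,
Generalized Picard lattices arising from half-integral conditions,
\emph{Publ. Math. IH\'ES} \textbf{63} (1986), 91--106.

\bibitem[S]{S}
Y.-T. Siu,
Some recent results in complex manifold theory related to vanishing theorems
for the semipositive case, in \emph{Arbeitstagung Bonn 1984},
Lecture Notes in Math. \textbf{1111}, Springer, 1985, 169--192.

\bibitem[Th]{Th}
W. P. Thurston,
Shapes of polyhedra and triangulations of the sphere,
\emph{Geom. Topol. Monogr.} \textbf{1} (1998), 511--549.

\bibitem[To]{To}
D. Toledo,
Maps between complex hyperbolic surfaces,
\emph{Geom. Dedicata} \textbf{97} (2003), 115--128.

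\bibitem[YY]{YY}
T. Yamazaki and M. Yoshida,
On Hirzebruch's examples of surfaces with $c_1^2=3c_2$,
\emph{Math. Ann.} \textbf{266} (1984), 421--431.

\end{thebibliography}

\end{document}
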